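\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}^2}
\newcommand{\Hp}{H_{\mathrm p}}
\newcommand{\HH}{\mathcal{H}_{\mathrm p}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tl}{\tau_{\mathrm l}}
\newcommand{\tr}{\tau_{\mathrm r}}
\newcommand{\Pd}{P_{\mathrm d}}
\newcommand{\Pc}{P_{\mathrm c}}
\renewcommand{\Re}{\operatorname{Re}}
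\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ran}{\operatorname{ran}}

\title{Complete Ionization by Incoherent Radiation\\ at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a Schrödinger operator, possibly with a Coulomb potential, coupled linearly to a Bose field with a stationary photon density. The coupling is of short range in space and decays exponentially in frequency. We prove that for every nonzero coupling constant and every initial state, the probability of any given atomic state tends to zero as $t\to\infty$. In particular the Liouvillian has no eigenvalues. No Fermi golden rule is assumed, and the radiation need not be thermal: it may occupy an arbitrarily narrow band far below the ionization threshold. For thermal radiation and weak coupling we also remove the exponential decay in frequency. The proof combines a Carleman estimate with analyticity in time and in the amplitude of a classical pulse.
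\end{abstract}

\section{Introduction}

An atom left in black-body radiation should not survive. The radiation contains photons of every frequency, and sooner or later one of them removes the electron. This is \emph{thermal ionization}. One expects that neither thermal equilibrium nor energetic photons are essential. Incoherent radiation in one low frequency band should also ionize the atom, by absorption of many photons, whatever the size of the coupling.

The rigorous theory begins with \textsc{Fröhlich} and \textsc{Merkli} \cite{FM} and \textsc{Fröhlich}, \textsc{Merkli} and \textsc{Sigal} \cite{FMS}. For idealized interactions they proved that zero is not an eigenvalue of the Liouvillian, which excludes normal invariant states. The work closest to the present one is that of \textsc{Hasler} and \textsc{Siebert} \cite{HS}. They treat a smooth compactly supported potential without zero-energy resonance, and a coupling by multiplication operators with a spatial cutoff. These papers use positive commutators, and they assume Planck's law, a small coupling constant and a Fermi golden rule condition. For finite-dimensional atoms at arbitrary coupling see \textsc{Møller} \cite{Mo}. For classical time-dependent potentials, ionization was studied in the Markovian case by \textsc{Pillet} \cite{Pi} and in the periodic case by \textsc{Costin}, \textsc{Costin} and \textsc{Lebowitz} \cite{CCL}.

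In this paper we prove a dynamical statement for the model of \cite{HS}: the atom is ionized completely as $t\to\infty$, from every initial state and without time averaging. The coupling constant is arbitrary, the potential may be of long range, and the photon density is essentially arbitrary. The form factor need not factorize or be nonzero at any particular frequency. Away from Planck's law the dynamical statement is the relevant one, since the absence of normal invariant states would not exclude a bound non-equilibrium steady state. We require exponential ultraviolet decay, which is more than \cite{HS} asks. A second theorem removes this requirement at weak coupling, and contains the main theorem of \cite{HS} without its golden rule condition.

Several tools are borrowed. The Carleman estimate adapts the spherical energy method of \textsc{Datchev} \cite{Da} and its versions for bounded potentials \cite{KV,Sh,Vo}. The splitting into incoming and outgoing states is that of the Enss method, in the form given in \cite{Je}. Playing a one-sided energy bound against vanishing on a time interval is \textsc{Hegerfeldt}'s argument \cite{He}. Here it is applied after a Fourier transformation in the amplitude of a pulse.

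Section \ref{sec:model} contains the model, the results and an outline of the proof. Section \ref{sec:pulse} introduces the dynamics driven by a classical pulse. The Carleman estimate is proved in Section \ref{sec:carleman}, and in Section \ref{sec:amplitude} we use it to study the dependence on the amplitude. The main theorems are deduced in Section \ref{sec:proofs}.

\section{Model and the Main Result}\label{sec:model}

We write $\jp{x}=(1+|x|^2)^{1/2}$ and fix $0<\delta\le 1/10$. All hypotheses become weaker as $\delta$ decreases.

\subsection{The Atom}

On $\HH=L^2(\R^3)$ let $\Hp=-\Delta+V$, with domain $H^2(\R^3)$. We assume:
\begin{itemize}
\item[(H)] $V=V_1+V_2$ with real $V_1,V_2$, where $|V_1(x)|\le C|x|^{-1}\jp{x}^{-\delta}$, and $V_2$ is smooth with $|\partial^\gamma V_2(x)|\le C_\gamma\jp{x}^{-\delta-|\gamma|}$ for all $\gamma$.
\end{itemize}
This includes the Coulomb potential and every $V\in C_c^\infty(\R^3)$.

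\begin{prop}\label{prop:atom}
Assume \emph{(H)}.
\begin{itemize}
\item[(a)] The operator $H=-\Delta+V_2$ has purely absolutely continuous spectrum in $(0,\infty)$. Let $P^\pm$ be the spectral projections of the generator of dilations onto $\pm(0,\infty)$. For $f\in C_c^\infty((0,\infty))$ and $t\ge0$,
\[
\|\jp{x}^{-1-\delta}e^{\mp itH}f(H)P^\pm\|\le C\jp{t}^{-1-\delta/2}.
\]
\item[(b)] If $e^{-it\Hp}\varphi$ vanishes on a fixed nonempty open set $\OO$ for all $t$, then $\varphi=0$.
\end{itemize}
\end{prop}

\begin{proof}
For (a) see \cite{Je}. The vectors in (b) form a closed subspace that reduces $\Hp$, so we may assume that $\varphi$ has bounded spectral support. Then $v(y,x)=(\cosh(y\sqrt{\Hp})\varphi)(x)$ solves $(\partial_y^2+\Delta)v=Vv$ in $\R^4$ and vanishes on $\R\times\OO$. Since $V$ is locally bounded on the connected set $\R\times(\R^3\setminus\{0\})$, unique continuation \cite[Theorem XIII.63]{RS} gives $v=0$.
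\end{proof}

\subsection{The Quantized Field}

We use the Araki--Woods representation \cite{AW} in the glued form of \cite{JP}. Let $\FF$ be the bosonic Fock space over $\hh=L^2(\R\times\IS,\dd u\dd\Sigma)$, with vacuum $\Omega$ and number operator $N$. Put $\Phi(f)=a(f)+a^*(f)$ and $W(f)=e^{i\Phi(f)}$, so that
\begin{equation}\label{eq:shift}
W(f)^*\Phi(k)W(f)=\Phi(k)+2\Im\langle f,k\rangle .
\end{equation}
We write $f^t=e^{itu}f$, and $\hat f(\nu,\Sigma)$ for the unitary Fourier transform in $u$, normalized by $\widehat{f^t}(\nu)=\hat f(\nu-t)$.

The photon density is a measurable function $\rho\ge0$ on $\R_+\times\IS$. Planck's law is $\rho_\beta(\omega)=(e^{\beta\omega}-1)^{-1}$. If $\omega\sqrt{1+\rho}\,F\in L^2(\R_+\times\IS)$, we define $\tl F\in\hh$ by
\[
(\tl F)(\omega,\Sigma)=\omega\sqrt{1+\rho}\,F(\omega,\Sigma),\qquad
(\tl F)(-\omega,\Sigma)=-\omega\sqrt{\rho}\;\overline{F(\omega,\Sigma)}\qquad(\omega>0),
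\]
and $\tr F$ by the same formulas with $\rho$ and $1+\rho$ interchanged. The ranges of $\tl$ and $\tr$ are real subspaces, invariant under $f\mapsto f^t$, and
\begin{equation}\label{eq:leftright}
\Im\langle\tl F,(\tl F')^t\rangle=\Im\int\omega^2e^{it\omega}\overline FF'\dd\omega\dd\Sigma,\qquad
\Im\langle\tr F,(\tl F')^t\rangle=0 .
\end{equation}

\subsection{Liouvillian with Interaction}

The coupling is a family of multiplication operators $G(\omega,\Sigma)$ on $\HH$. Put $g_x=\tl(G(\cdot)(x))$ and $g'_x=\tr(G(\cdot)(x))$. On $\HH\otimes\HH\otimes\FF$, with particle variables $x$ and $y$, the Liouvillian is
\[
L_\lambda=\Hp\otimes1\otimes1-1\otimes\Hp\otimes1+1\otimes1\otimes\dG(u)+\lambda\Phi(g_x)-\lambda\Phi(g'_y).
\]
For $\rho=\rho_\beta$ this is the operator of \cite{HS}. Our conditions are the following.
\begin{itemize}
\item[(I1)] \emph{Regularity and spatial decay:} the map $x\mapsto g_x\in\hh$ is continuous, and
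\[
|\hat g_x(\nu,\Sigma)|\le C\jp{\nu}^{-1-\delta}\jp{x}^{-1-\delta}.
\]
\item[(I2)] \emph{Ultraviolet decay:} for some $\theta>0$, the same bound holds with $\cosh(\theta u)g_x$ in place of $g_x$.
\item[(I3)] \emph{Presence of radiation:} the open set $\OO=\{x:g_x\ne0\}$ is nonempty. There is an open set $\UU\subset\R_+\times\IS$ on which $\rho$ is smooth and positive, such that $G(\cdot)(x)$ is a nonzero element of $L^1_{\mathrm{loc}}(\UU)$ for every $x\in\OO$.
\end{itemize}
For Planck's law, (I3) just says $G\neq0$.

The interaction is $N^{1/2}$-bounded and changes $N$ by one. Hence its Dyson series converges on $\mathcal D=\bigcap_{c>0}D(e^{cN})$, preserves $\mathcal D$, and defines a unitary group. We take $L_\lambda$ to be the generator of this group. In the setting of \cite{HS} the operator is essentially self-adjoint, so the two definitions agree. Time-dependent equations below are solved by the same series.

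\subsection{Main Result}

We say that \emph{complete ionization} holds if
\begin{equation}\label{eq:CI}
\lim_{t\to\infty}\|(K\otimes1\otimes1)e^{-itL_\lambda}\Psi\|=0
\end{equation}
for every vector $\Psi$ and every compact operator $K$ on $\HH$. For example, $K$ may be the projection onto a bound state, or $1_{|x|\le R}\,1_{\Hp\le E}$. Clearly \eqref{eq:CI} implies that $L_\lambda$ has no eigenvalues.

\begin{thm}\label{thm:main}
Assume \emph{(H)} and \emph{(I1)--(I3)}. Then complete ionization holds for every $\lambda\neq0$. In particular, $L_\lambda$ has no eigenvalues.
\end{thm}

Thus under (H), (I1) and (I2), an atom with a bound state is ionized at positive temperature if and only if $\lambda G\neq0$.

For the second result put $\tilde g_x(\omega,\Sigma)=\sqrt\omega\,G(\omega,\Sigma)(x)$ and $\tilde g_x(-\omega,\Sigma)=-\overline{\tilde g_x(\omega,\Sigma)}$ for $\omega>0$.
\begin{itemize}
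\item[(I4)] $\tilde g$ is continuous in $x$ and $C^2$ in $u\in\R$, and $|\partial_u^k\tilde g_x|\le C\jp{u}^{-2}\jp{x}^{-6}$ for $k=0,1,2$.
\end{itemize}

\begin{thm}\label{thm:weak}
Let $V\in C_c^\infty(\R^3)$, and suppose that zero is neither an eigenvalue nor a resonance of $\Hp$. Assume \emph{(I4)} and $G\neq0$. For every $\beta_0>0$ there is $\lambda_0>0$ such that complete ionization holds whenever $\rho=\rho_\beta$, $\beta\ge\beta_0$ and $0<|\lambda|<\lambda_0$.
\end{thm}

The assumptions on $V$ are those of \cite{HS}. Their conditions on $G$ give (I4), if the bounds on their cutoff function $\kappa$ are read as including its derivatives, as in their proofs. Their golden rule condition is replaced here by $G\neq0$.

\begin{rem}
We do not prove ionization at large coupling when the ultraviolet decay is slower than exponential. We also do not treat couplings without spatial decay, and we obtain no rate in \eqref{eq:CI}.
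\end{rem}

\subsection{Application}

For Planck's law we have $g_x=b_\beta\tilde g_x$ with $b_\beta(u)=(u/(1-e^{-\beta u}))^{1/2}$. By scaling, $|b_\beta^{(k)}(u)|\le C(|u|+\beta^{-1})^{1/2-k}$. Integrate by parts once in $\hat g_x$, and once more on $|u|>1/|\nu|$. This shows that (I4) implies
\begin{equation}\label{eq:uniform}
|\hat g_x(\nu,\Sigma)|\le C\jp{\nu}^{-3/2}\jp{x}^{-6}\qquad\text{uniformly in }\beta\ge\beta_0 .
\end{equation}
If the bounds in (I4) hold with an extra factor $e^{-\theta|u|}$, the same argument gives (I2). So Theorem \ref{thm:main} covers, at all $\beta$ and all $\lambda\ne0$, every coupling of \cite{HS} whose cutoff decays exponentially together with two derivatives. The next corollary is a non-thermal example.

\begin{coro}
Assume \emph{(H)}, and let $G(\omega,\Sigma)(x)=\kappa(\omega)e^{i\omega\Sigma\cdot x}\chi(x)$. Here $\kappa\in C_c^\infty(\R_+)$, and $\chi\neq0$ is continuous with $|\chi|\le C\jp{x}^{-4}$. If $\sqrt\rho$ is smooth and $\kappa\rho\not\equiv0$, then complete ionization holds for all $\lambda\neq0$.
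\end{coro}

\begin{proof}
The function $g_x$ has compact support in $u$, and its first two derivatives in $u$ are $O(\jp{x}^{-2})$. This gives (I1) and (I2). Condition (I3) holds with $\UU=\{\rho>0\}$.
\end{proof}

\subsection{Overview of the Proof}

The radiation occasionally contains a fluctuation that resembles a given classical pulse. A particle that stayed near the nucleus at late times would therefore have to withstand pulses $s\,q(t,x)$ of every amplitude $s$ without being ejected at high speed.

Let $\psi_s(t)$ be the wave function driven by such a pulse. It is entire in $s$, and its exponential type is small at early times. If no fast particles are emitted, a Carleman estimate shows that $\psi_s$ has exponentially little weight at high energies, up to a factor $e^{C|s|^\alpha}$ with $\alpha<1$. Because $\alpha<1$, we can localize the Fourier transform in $s$ away from zero and keep this decay. The resulting function of $t$ is analytic on one side of the real axis and vanishes at early times, so it is zero. Hence $\psi_s$ does not depend on $s$. This means that the particle is not where the pulse acts, and unique continuation finishes the proof.

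\section{The Dynamics Driven by a Pulse}\label{sec:pulse}

In this section we assume (H), (I1), (I3) and $\lambda\neq0$.

Let $U(t)$ be the propagator of $\Hp+\lambda\Phi(g_x^t)$ on $\HH\otimes\FF$, with $U(0)=1$. Let $U'(t)$ be that of $-\Hp-\lambda\Phi((g'_y)^t)$, acting on the second particle and the field. By \eqref{eq:leftright} the two interactions commute at all times. Hence the Dyson series factorizes, and $e^{it\dG(u)}e^{-itL_\lambda}=U'(t)U(t)$. Since $U'(t)$ and $\dG(u)$ commute with $K$, we may replace $e^{-itL_\lambda}$ by $U(t)$ in \eqref{eq:CI} and drop the second particle.

Write $\jp{\varphi|\psi}\in\FF$ for the partial inner product of $\varphi\in\HH$ with $\psi\in\HH\otimes\FF$. By linearity and density it suffices to prove
\begin{equation}\label{eq:goal}
\|\jp{\varphi|\psi(t)}\|\to0\quad(t\to\infty)\qquad\text{for all }\varphi\in\HH,
\end{equation}
where $\psi(t)=U(t)\Psi$ and $\Psi=\varphi_0\otimes W(h)\Omega$, with $\|\varphi_0\|=1$ and $\hat h\in C_c(\R\times\IS)$. We fix such a $\Psi$.

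A \emph{pulse} is a potential of the form
\[
q(t,x)=2\Im\int\omega^2e^{it\omega}\overline{F(\omega,\Sigma)}\,G(\omega,\Sigma)(x)\dd\omega\dd\Sigma,\qquad F\in C_c^\infty(\UU).
\]
It contains only a bounded set of time frequencies. We have $q=2\Im\langle k,g_x^t\rangle$ with $k=1_{u>0}\,uF/\sqrt{1+\rho}\in C_c^\infty$, so (I1) gives
\begin{equation}\label{eq:qbound}
|q(t,x)|\le C\jp{t}^{-1-\delta}\jp{x}^{-1-\delta}.
\end{equation}
Time translates of pulses are pulses. By (I3), the open sets $\{x:q(0,x)\neq0\}$ cover $\OO$. For $s,t_0\in\R$, let $\psi_{s,t_0}$ be the solution of
\begin{equation}\label{eq:driven}
i\partial_t\psi_{s,t_0}=\big(\Hp+s\,q(t-t_0,x)+\lambda\Phi(g_x^t)\big)\psi_{s,t_0}
\end{equation}
with initial value $\Psi$ at $t=0$.

\subsection{Photons near the Atom}

Define $N_t=\dG(\jp{\nu-t}^{-1-\delta})$ and $\|k\|_*=\|\jp{\nu}^{(1+\delta)/2}\hat k\|$. The standard estimates for creation and annihilation operators, and (I1), give
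\begin{equation}\label{eq:field}
\|a^\#(k^t)\xi\|\le\|k\|_*\|(N_t+1)^{1/2}\xi\|,\qquad\|g_x\|_*\le C\jp{x}^{-1-\delta}.
\end{equation}
Let $a(\nu)$ denote annihilation in the Fourier variable. We suppress $\Sigma$.

\begin{lemma}\label{lem:number}
We have $\|e^{N_t/2}\psi_{s,t_0}(t')\|\le C$, uniformly in $s,t_0,t,t'\in\R$. For $t\ge0$,
\begin{equation}\label{eq:pull}
\|a(\nu)\psi_{s,t_0}(t)\|\le|\hat h(\nu)|+|\lambda|\int_0^t\|\hat g_x(\nu-t')\psi_{s,t_0}(t')\|\dd t'.
\end{equation}
\end{lemma}

\begin{proof}
The vector $a(\nu_1)\cdots a(\nu_k)\psi_{s,t_0}$ has norm $\prod_i|\hat h(\nu_i)|$ at $t=0$. It solves \eqref{eq:driven} with the additional source $\lambda\sum_i\hat g_x(\nu_i-t)\prod_{l\ne i}a(\nu_l)\psi_{s,t_0}$. Duhamel's formula gives \eqref{eq:pull} and, by induction,
\[
\|a(\nu_1)\cdots a(\nu_k)\psi_{s,t_0}(t')\|\le\prod_{i=1}^k\Big(|\hat h(\nu_i)|+\Big|\lambda\int_0^{t'}\sup_x|\hat g_x(\nu_i-\sigma)|\dd\sigma\Big|\Big)\le C^k .
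\]
Put $n(\nu)=\exp(\jp{\nu-t}^{-1-\delta})-1$. Normal ordering of $e^{N_t}=\Gamma(1+n)$ gives
\[
\|e^{N_t/2}\psi_{s,t_0}(t')\|^2=\sum_{k\ge0}\frac1{k!}\int n(\nu_1)\cdots n(\nu_k)\,\|a(\nu_1)\cdots a(\nu_k)\psi_{s,t_0}(t')\|^2\le e^{C^2\|n\|_{L^1}}.\qedhere
\]
\end{proof}

\subsection{Late Pulses}

The next lemma expresses that a pulse is a possible fluctuation of the radiation. It is the only place where we use that $\rho>0$ on $\UU$.

\begin{lemma}\label{lem:late}
Let $s\in\R$ and $\varepsilon>0$. There are operators $B_{t_0}$ on $\FF$, bounded uniformly in $t_0$, such that for all large $t_0$
\[
\sup_{t\in\R}\|\psi_{s,t_0}(t)-B_{t_0}\psi(t)\|\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $f=(s/\lambda)\tl F$. By \eqref{eq:shift} and \eqref{eq:leftright},
\[
\psi_{s,t_0}(t)=W(f^{t_0})^*U(t)W(f^{t_0})\Psi ,
\]
and $W(k)$ commutes with $U(t)$ for every $k\in\ran\tr$.

The map $\tr$ is linear on $u>0$ and antilinear on $u<0$. Hence $\tr F'\mp i\tr(iF')=2\cdot1_{\pm u>0}\,\tr F'$. Since $\rho$ is smooth and positive on the support of $F$, it follows that $f$ lies in the complex span of $\ran\tr$. The vectors $W(k)\Omega$ with $k\in\ran\tr$ are total in the Fock space over the closure of this span. So there is a finite sum with
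\[
\Big\|W(f)\Omega-\sum_jc_jW(k_j)\Omega\Big\|<\varepsilon,\qquad k_j\in\ran\tr .
\]
For every $k\in\hh$ we have $W(k^{t_0})\to\langle\Omega,W(k)\Omega\rangle$ weakly as $t_0\to\infty$, by the Riemann--Lebesgue lemma. Expanding the square with the Weyl relations, we find $\|(W(f^{t_0})-\sum_jc_jW(k_j^{t_0}))\Psi\|<\varepsilon$ for large $t_0$. Take $B_{t_0}=W(f^{t_0})^*\sum_jc_jW(k_j^{t_0})$.
\end{proof}

\subsection{Absence of Flux at Late Times}

Let $\E=i\partial_t$. A function of $t$ \emph{has energies in} a closed set $J$ if it is a superposition, in the sense of distributions, of the functions $e^{-iEt}$ with $E\in J$. Fix $\eta\in C_c^\infty((-1,1))$ with $\sum_{j\in\mathbb Z}\eta(\cdot-j)=1$, and put $\eta_j=\eta(\cdot-j)$. Then $\eta_j(\E)$ is convolution with a Schwartz function whose modulus does not depend on $j$.

By \eqref{eq:field} and Lemma \ref{lem:number}, $\jp{x}^{1+\delta}\Phi(g_x^t)\psi_{s,t_0}(t)$ is bounded in $\HH\otimes\FF$. Applying $\eta_j(\E)$ to \eqref{eq:driven}, we see that $\eta_j(\E)\psi_{s,t_0}$ and its time derivatives are bounded in $H^2(\R^3;\FF)$, uniformly in $t$ and $t_0$. Let $\Pi_{r_0}$ be the indicator function of $r_0\le|x|\le4r_0$.

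\begin{lemma}\label{lem:flux}
For $j\ge3$ we have $\displaystyle\lim_{r_0\to\infty}\limsup_{t\to\infty}\|\Pi_{r_0}(\eta_j(\E)\psi)(t)\|=0$.
\end{lemma}

\begin{proof}
Let $z=\eta_j(\E)\psi$ and $H=-\Delta+V_2$. By Hardy's inequality, $(\E-H)z=\jp{x}^{-1-\delta}k$, where $k$ is bounded and has energies in $[j-1,j+1]$. We use that $\int\|\Pi_{r_0}T(\sigma)\|\dd\sigma\to0$ as $r_0\to\infty$, whenever the $T(\sigma)$ are compact operators on $\HH$ with integrable norm.

Choose a real $f\in C_c^\infty((0,\infty))$ with $f=1$ on $[j-2,j+2]$, and $\tilde\eta\in C_c^\infty((j-2,j+2))$ with $\tilde\eta=1$ near $[j-1,j+1]$. Then $(1-f(H)^2)z=T*k$, where
\[
T(\sigma)=\frac1{2\pi}\int e^{-iE\sigma}\tilde\eta(E)(1-f(H)^2)(E-H)^{-1}\jp{x}^{-1-\delta}\dd E
\]
is compact and decays rapidly in $\sigma$. So this part of $z$ satisfies the claim.

Write $f(H)^2=Q_++Q_-$ with $Q_\pm=f(H)P^\pm f(H)$. The operator $Q_\pm e^{-i\sigma H}\jp{x}^{-1-\delta}$ is compact. By Proposition \ref{prop:atom}(a), its norm is integrable over $\mp\sigma\ge0$. Duhamel's formula gives
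\[
\big\|\Pi_{r_0}Q_\pm\big(z(t)-e^{-itH}e^{it_1H}z(t_1)\big)\big\|\le\varepsilon(r_0)\qquad\text{if }\pm(t_1-t)\ge0,
\]
where $\varepsilon(r_0)\to0$. For the lower sign take $t_1=0$. For the upper sign let $t_1\to\infty$ along a sequence on which $e^{it_1H}z(t_1)$ converges weakly. We obtain vectors $z_\pm$ with $\|\Pi_{r_0}Q_\pm(z(t)-e^{-itH}z_\pm)\|\le\varepsilon(r_0)$ for all $t\ge0$. Finally, $\Pi_{r_0}Q_\pm e^{-itH}\to0$ strongly as $t\to\infty$, by compactness and absolute continuity.
\end{proof}

\section{A Carleman Estimate}\label{sec:carleman}

Let $R\ge1$, $r=|x|$ and $r_+=1+r$. A prime denotes $\partial_r$. Constants do not depend on $R$ unless we say so. Put
\[
\ell(r)=\frac9{10\,r_+}\min\{1,(R/r_+)^\delta\},\qquad
p(r)=R\min\big\{(R/r_+)^{(1+2\delta)/3},(R/r_+)^{1+\delta}\big\}.
\]
Considering $r_+<R$ and $r_+>R$ separately, and using $\delta\le1/10$, one checks that
\begin{gather}
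\int_0^\infty p\dd r\le CR^2,\qquad\ell p^2+2pp'\ge\ell\,(p^2/9-3R^2),\qquad p'^2\le3\ell p^2,\label{eq:p1}\\
r_+^{-2-2\delta}\le2\ell^2,\qquad r_+^{-2-2\delta}\le2R^{-4-2\delta}\,p\,\ell\,(R^2+p^2).\label{eq:p2}
\end{gather}
Next define
\[
w_1(t,r)=e^{\int_0^r\ell}\min\{1,r/\jp{t}\}^{1+\delta},\qquad w(t,r)=\frac1\pi\int\frac{w_1(t',r)}{1+(t-t')^2}\dd t'.
\]
We have $w_1'/w_1=\ell+(1+\delta)r^{-1}1_{r<\jp{t}}$. So the following linear inequalities hold for $w_1$, and therefore for $w$:
\begin{equation}\label{eq:w1}
\ell w\le w'\le2w/r,\qquad|\partial_tw|\le w',\qquad w\le Cr\jp{r}^\delta w'.
\end{equation}
Moreover,
\begin{equation}\label{eq:w2}
\frac{\min\{1,r\}^2}{C\jp{t}^{2}}\le w(t,r)\le CR\min\{1,r/\jp{t}\}^{1+\delta},\qquad w(t,r)\le2\jp{t-t'}^2w(t',r).
\end{equation}
In particular,
\begin{equation}\label{eq:w3}
w\ell\le CR^2\min\{r_+^{-1-\delta},\jp{t}^{-1-\delta}\}.
\end{equation}
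Let $\Theta(r)=\int_0^rp$ and $\dd\mu=we^{2\Theta}\dd t\dd x$. We call a sequence of functions $z^n:\R\to\HH\otimes\FF$ \emph{flux-free} if
\[
\lim_{r_0\to\infty}\ \sup_{t\in\R}\ \limsup_{n\to\infty}\|\Pi_{r_0}z^n(t)\|=0 .
\]

\begin{prop}\label{prop:carleman}
Assume \emph{(H)}. There is $C_0\ge2$ such that the following holds for $R\ge1$ and $E\ge C_0R^2$. Let $z^n$ be a flux-free sequence, bounded in $C_b^1(\R;H^2(\R^3;\FF))$, with energies in $[E,\infty)$. Then
\[
\limsup_n\int\ell\,(E+p^2)\|z^n\|_\FF^2\dd\mu\le20\limsup_n\int\frac{\|(\Hp-\E)z^n\|_\FF^2}{\ell+p}\dd\mu .
\]
\end{prop}

\begin{proof}
We omit $n$. Regard $v=re^\Theta z$ and $k=re^\Theta(\Hp-\E)z$ as functions of $(t,r)$ with values in $L^2(\IS;\FF)$. With $\Lambda=-\Delta_{\IS}\ge0$,
\[
v''+(\E+p^2-V_2-r^{-2}\Lambda)v=2pv'+(p'+V_1)v-k .
\]
Put
\[
m=\|v'\|^2+\Re\langle v,(\E+p^2-V_2-r^{-2}\Lambda)v\rangle,\qquad M(r)=\int wm\dd t .
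\]
We have $\partial_r\Re\langle v,\E v\rangle=2\Re\langle v',\E v\rangle+\partial_t\Re\langle v,iv'\rangle$. After an integration by parts in $t$,
\begin{equation}\label{eq:Mprime}
\begin{aligned}
M'=\int\Big\{&(w'+4wp)\|v'\|^2+w'\Re\langle v,\E v\rangle+(w'p^2+2wpp')\|v\|^2\\
&+(2w/r-w')r^{-2}\langle v,\Lambda v\rangle+2w\Re\langle v',p'v-k\rangle\\
&+2w\Re\langle v',V_1v\rangle-\langle v,(wV_2)'v\rangle-(\partial_tw)\Re\langle v,iv'\rangle\Big\}\dd t .
\end{aligned}
\end{equation}

\emph{Step 1: the energy term.} Let $h(t)=(t-t'-i)^{-1}$. It has energies in $[0,\infty)$, so $hv\in H^1(\R)$ has energies in $[E,\infty)$. Since $|\partial_th|\le|h|$,
\[
\int|h|^2\Re\langle v,\E v\rangle\dd t\ge(E-1)\int|h|^2\|v\|^2\dd t .
\]
The weight $w'(\cdot,r)$ is a positive superposition of the functions $|h|^2$. So the same inequality holds with $w'$ in place of $|h|^2$.

\emph{Step 2: a differential inequality.} By \eqref{eq:w1}, the term with $\Lambda$ is nonnegative. By (H) and \eqref{eq:w1}, the last line of \eqref{eq:Mprime} is bounded in modulus by $\frac12w'\|v'\|^2+Cw'\|v\|^2$. By \eqref{eq:p1},
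\[
2|p'|\,\|v'\|\|v\|\le p\|v'\|^2+3\ell p\|v\|^2\le p\|v'\|^2+\ell\,(p^2/100+225)\|v\|^2 .
\]
Also $2\|v'\|\|k\|\le\frac12(\ell+p)\|v'\|^2+2\|k\|^2/(\ell+p)$. Take $C_0$ so large that $E-1-C\ge3E/4$ and $3R^2+225\le E/2$. Using $w'\ge\ell w$ and \eqref{eq:p1}, we obtain
\begin{equation}\label{eq:diffineq}
M'(r)\ge\int w\Big\{\frac1{10}\ell\,(E+p^2)\|v\|^2-\frac{2\|k\|^2}{\ell+p}\Big\}\dd t .
\end{equation}

\emph{Step 3: boundary terms.} In this step constants may depend on $R$ and on the bounds for $z^n$. The integral $\int|m|\dd r$ is bounded in $t$. So \eqref{eq:w2} gives $\int_0^1|M|r^{-1}\dd r<\infty$, and $M$ tends to zero along a sequence $r\to0$. Integrate \eqref{eq:diffineq} from $0$ to $r_1$, and average over $r_1\in[2r_0,3r_0]$:
\[
\frac1{10}\int_{|x|\le2r_0}\ell\,(E+p^2)\|z\|_\FF^2\dd\mu\le2\int\frac{\|(\Hp-\E)z\|_\FF^2}{\ell+p}\dd\mu+\frac1{r_0}\int_{2r_0}^{3r_0}M\dd r .
\]
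By \eqref{eq:w3}, the region $|x|>2r_0$ would add only $O(r_0^{-\delta})$ to the left side.

Interpolation between $L^2$ and $H^2$ gives $\int_{2r_0}^{3r_0}\max\{m,0\}\dd r\le C\|\Pi_{r_0}z(t)\|$. Since $w$ increases in $r$, the last term above is at most
\[
\frac C{r_0}\int w(t,3r_0)\,\|\Pi_{r_0}z(t)\|\dd t .
\]
By \eqref{eq:w2} we have $\int w(t,3r_0)\dd t\le Cr_0$. Let $n\to\infty$, using Fatou's lemma, and then let $r_0\to\infty$.
\end{proof}

\section{Dependence on the Amplitude}\label{sec:amplitude}

The following proposition is the core of the paper.

\begin{prop}\label{prop:rigid}
Assume \emph{(H)}, \emph{(I1)}, \emph{(I3)}, and either \emph{(I2)} or $\lambda=0$. Let $q$ be a pulse and let $t_n\to\infty$. For $s\in\R$ let $\psi_s^n$ solve
\begin{equation}\label{eq:driven0}
i\partial_t\psi^n_s=\big(\Hp+s\,q(t,x)+\lambda\Phi(g_x^t)\big)\psi_s^n,\qquad\psi_s^n(-t_n)=\Psi_n ,
\end{equation}
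where $\Psi_n\in\mathcal D$ is a unit vector that does not depend on $s$. Suppose that
\begin{itemize}
\item[(a)] $\|e^{N_t/2}\psi_s^n(t')\|$ is bounded uniformly in $n,s,t,t'$;
\item[(b)] for every $s$ and every $j\ge3$, the sequence $\eta_j(\E)\psi_s^n$ is flux-free.
\end{itemize}
Then $\|\jp{q(t)\varphi|\psi_0^n(t)}\|\to0$ as $n\to\infty$, for all $t\in\R$ and $\varphi\in\HH$.
\end{prop}

We prove it in the next two subsections, under its hypotheses. Put $\alpha=2/(2+\delta)<1$. If $\lambda=0$, put $\theta=1$.

\subsection{Decay at High Energy}

\begin{lemma}\label{lem:decay}
There is $c>0$ with the following property. For every compact $A\subset\R^3\setminus\{0\}$ there is $C$ such that, for all $s\in\R$ and $j\ge0$,
\[
\limsup_n\int\jp{t}^{-2}\|1_A(x)(\eta_j(\E)\psi_s^n)(t)\|^2\dd t\le e^{C\jp{s}^\alpha-cj}.
\]
\end{lemma}

\begin{proof}
Let $z_j=\eta_j(\E)\psi_s^n$ and $E_0=C_0R^2$, with $R$ to be chosen. Put
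\[
Z_j=\limsup_n\int\ell\,(|j|+E_0+p^2)\|z_j\|_\FF^2\dd\mu\qquad(j\in\mathbb Z).
\]
By \eqref{eq:p1} and \eqref{eq:w3}, we have $Z_j\le e^{CR^2}\jp{j}$.

Choose smooth real cutoffs $\vartheta_i(u)$, with uniformly bounded derivatives, equal to $1$ for $\big||u|-|i|\big|\le2$ and to $0$ for $\big||u|-|i|\big|\ge3$. If (I2) holds, then
\[
\|\vartheta_ig_x\|_*\le Ce^{-\theta|i|}\jp{x}^{-1-\delta}.
\]
The field mode $u$ shifts energies by $\pm u$, and $q$ shifts them by a bounded amount. Hence, for some $D$ depending only on $q$,
\[
(\Hp-\E)z_j=-\sum_{i\in\mathbb Z}\eta_j(\E)\Big[\big(s\,1_{|i|\le D}\,q+\lambda\Phi((\vartheta_ig_x)^t)\big)z_{j+i}\Big].
\]
By the last inequality in \eqref{eq:w2}, $\eta_j(\E)$ is bounded on $L^2(w\dd t)$, uniformly in $j$, $r$ and $R$. Using \eqref{eq:qbound}, \eqref{eq:field} and the Cauchy--Schwarz inequality, we get for each $x$
\[
\int w\|(\Hp-\E)z_j\|_\FF^2\dd t\le Cr_+^{-2-2\delta}\sum_ie^{-\theta|i|}\int w\,\big\|(s^2+1+N_t)^{1/2}z_{j+i}\big\|_\FF^2\dd t .
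\]
For $j\ge0$ and $\varepsilon>0$ we have $N_t\le\varepsilon j+Ce^{-\varepsilon j/2}e^{N_t}$. By (a), the vectors $e^{N_t/2}z_{j+i}(t)$ are uniformly bounded in $\HH\otimes\FF$.

For $j\ge E_0+1$ we apply Proposition \ref{prop:carleman} with $E=j-1$. This is allowed by (b), and because \eqref{eq:driven0} and (a) bound $z_j$ in $C_b^1(\R;H^2)$. We use the second inequality of \eqref{eq:p2} for the term with $s^2$, and the first for the other terms. Since $j\le C\jp{i}(|j+i|+E_0)$, the result is
\begin{equation}\label{eq:recursion}
Z_j\le C\big(s^2R^{-4-2\delta}+R^{-2}+\varepsilon\big)\sum_i\jp{i}e^{-\theta|i|}Z_{j+i}+e^{CR^2-\varepsilon j/2}.
\end{equation}
Fix $\varepsilon$ small, and take $R=C_1\jp{s}^{1/(2+\delta)}$ with $C_1$ large. We can arrange, for all $s$, that the factor in front of the sum, multiplied by $\sum_i\jp{i}e^{-\theta|i|/2}$, is at most $1/2$.

Let $c=\min\{\theta,\varepsilon\}/2$ and $J\ge0$, and consider
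\[
S=\sup_je^{c(J-|j-J|)}Z_j<\infty .
\]
Note that $J-|j-J|\le j$. So the terms with $j<E_0+1$ are at most $e^{CR^2}$. By \eqref{eq:recursion}, the other terms are at most $S/2+e^{CR^2}$. Hence $S\le e^{CR^2}$, with $C$ independent of $J$, and $Z_J\le e^{CR^2-cJ}$. The lemma follows from $R^2=C_1^2\jp{s}^\alpha$ and the lower bound in \eqref{eq:w2}.
\end{proof}

\subsection{Analyticity and Causality}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
\emph{Step 1.} We claim that for all $s,t\in\R$ and $\varphi\in\HH$,
\begin{equation}\label{eq:indep}
\|\jp{\varphi|\psi_s^n(t)-\psi_0^n(t)}\|\to0 .
\end{equation}
By density we may assume $\varphi\in C_c^\infty(\R^3\setminus\{0\})$. Let $\xi_n\in\FF$ be arbitrary unit vectors, and put $y^n_s(t)=\langle\varphi\otimes\xi_n,\psi_s^n(t)\rangle$. These functions are uniformly bounded. They are locally equicontinuous in $(s,t)$, by \eqref{eq:driven0}, \eqref{eq:qbound} and (a). So it suffices to show that every locally uniform limit $y_s(t)$ of a subsequence is independent of $s$.

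Choose $\alpha'\in(\alpha,1)$. Let $k\in C_c^\infty(\R\setminus\{0\})$ satisfy $|\hat k(s)|\le Ce^{-c'|s|^{\alpha'}}$ for some $c'>0$. Such Gevrey functions are dense in $C_c^\infty(\R\setminus\{0\})$, see \cite[Section 1.3]{Ho}. Consider the bounded continuous function
\[
Y(t)=\int\hat k(s)\,y_s(t)\dd s .
\]

First, $Y$ vanishes at early times. The Dyson series in $sq$ shows that $s\mapsto y_s^n(t)$ is entire. If $t\le-T$ and $t_n\ge T$, its exponential type is at most $\int_{-\infty}^{-T}\|q(t')\|_\infty\dd t'\le CT^{-\delta}$. It is bounded for real $s$. By the Paley--Wiener--Schwartz theorem, its Fourier transform is supported in $[-CT^{-\delta},CT^{-\delta}]$. For large $T$ this interval misses the support of $k$, so $Y(t)=0$ for $t\le-T$.

Second, Lemma \ref{lem:decay} and $\alpha'>\alpha$ give
\[
\|\jp{t}^{-1}\eta_j(\E)Y\|_{L^2}\le Ce^{-cj/2}\qquad(j\ge0).
\]
The function $\eta_j(\E)Y$ has energies in $[j-1,j+1]$. So it is entire, and bounded by $C\jp{t}e^{-cj/2+j|\Im t|}$ for $|\Im t|\le c$. Hence $Y_+=\sum_{j\ge0}\eta_j(\E)Y$ is holomorphic in $|\Im t|<c/2$. The remainder $Y-Y_+$ has energies in $(-\infty,0]$, so it is the boundary value of a function holomorphic in $\Im t>0$.

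Thus $Y$ is the boundary value of a function holomorphic in $0<\Im t<c/2$, and it vanishes on a half-line. By the reflection principle, $Y=0$. Since $k$ was arbitrary, the Fourier transform of $s\mapsto y_s(t)$ is supported in $\{0\}$. So this function is a bounded polynomial, hence constant. This proves \eqref{eq:indep}.

\emph{Step 2.} Let $\varphi\in D(\Hp)$. Subtract the equations \eqref{eq:driven0} for $s$ and for $0$, pair with $\varphi$, and integrate over $[t',t'']$. The field terms are bounded uniformly in $s$ and $n$, by (a). To all other terms we apply \eqref{eq:indep} and dominated convergence. This gives
\[
|s|\,\limsup_n\Big\|\int_{t'}^{t''}\jp{q(t)\varphi|\psi_0^n(t)}\dd t\Big\|\le C ,
\]
with $C$ independent of $s$. So the upper limit is zero. The integrands are equicontinuous in $t$, hence they tend to zero pointwise. The case of general $\varphi$ follows by density.
\end{proof}

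\section{Proof of the Main Theorems}\label{sec:proofs}

\subsection{Arbitrary Coupling}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal S$ be the closed subspace of all $\varphi\in\HH$ for which $\|\jp{\varphi|\psi(t)}\|\to0$. By \eqref{eq:goal} we have to show that $\mathcal S=\HH$.

Let $q$ be a pulse and let $t_n\to\infty$. The functions
\[
\psi_s^n(t)=e^{-it_n\dG(u)}\psi_{s,t_n}(t_n+t)
\]
solve \eqref{eq:driven0}. Hypothesis (a) of Proposition \ref{prop:rigid} holds by Lemma \ref{lem:number}. The operator $B_{t_n}$ of Lemma \ref{lem:late} commutes with $\Pi_{r_0}$ and $\eta_j(\E)$. Hence, for large $n$ and all $t$ and $r_0$,
\[
\|\Pi_{r_0}(\eta_j(\E)\psi_s^n)(t)\|\le C_{s,\varepsilon}\|\Pi_{r_0}(\eta_j(\E)\psi)(t_n+t)\|+C\varepsilon .
\]
So (b) follows from Lemma \ref{lem:flux}. Since the sequence $t_n$ was arbitrary, the proposition gives $q(0)\varphi\in\mathcal S$ for all pulses $q$ and all $\varphi$. Therefore $L^2(\OO)\subset\mathcal S$.

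Next we show that $\jp{\varphi|\Phi(g_x^t)\psi(t)}\to0$ for every $\varphi\in\HH$. The function $x\mapsto\overline{\varphi(x)}g_x$ vanishes outside $\OO$. In the norm $(\int\|\cdot\|_*^2\dd x)^{1/2}$ it is a limit of finite sums $\sum_i\overline{\varphi_i(x)}k_i$ with $\varphi_i\in L^2(\OO)$. By \eqref{eq:field} and Lemma \ref{lem:number}, the resulting error in $\jp{\varphi|a^*(g_x^t)\psi(t)}$ is small uniformly in $t$. For each term of such a sum,
\[
\|a^*(k_i^t)\jp{\varphi_i|\psi(t)}\|^2\le C\,\|\jp{\varphi_i|\psi(t)}\|\,\|(N_t+1)\psi(t)\|\to0 .
\]
The annihilation part is treated in the same way.

Duhamel's formula now gives $\jp{\varphi|\psi(t+\sigma)}-\jp{e^{i\sigma\Hp}\varphi|\psi(t)}\to0$ for each fixed $\sigma$. So $\mathcal S$ is invariant under $e^{i\sigma\Hp}$. If $\varphi\perp\mathcal S$, then $e^{-i\sigma\Hp}\varphi$ vanishes on $\OO$ for all $\sigma$, and $\varphi=0$ by Proposition \ref{prop:atom}(b).
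\end{proof}

\subsection{Weak Coupling without Exponential Decay}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Conditions (H), (I1) and (I3) hold, with $\UU=\R_+\times\IS$. Let $\Pd$ be the finite-rank projection onto the eigenvectors of $\Hp$, and let $\Pc=1-\Pd$. By \cite{JK},
\begin{equation}\label{eq:JK}
\|\jp{x}^{-3}e^{-it\Hp}\Pc\jp{x}^{-3}\|\le C\jp{t}^{-3/2}.
\end{equation}
Pulses do not depend on $\lambda$ or $\beta$. By \eqref{eq:uniform} they satisfy $\|\jp{x}^3q(t)\|_\infty\le C\jp{t}^{-3/2}$. Put
\[
m=\limsup_{t\to\infty}\|\jp{x}^{-3}\psi(t)\| .
\]
We show that $m=0$, which implies \eqref{eq:goal}. Constants below may depend on the auxiliary data $q,s,\zeta$, but not on $\Psi$, on $\beta\ge\beta_0$ or on $\lambda\in[-1,1]$.

\emph{Step 1: the field and the continuous spectrum.} Duhamel's formula gives
\[
\|\psi_{s,t_0}(t)-\psi(t)\|\le|s|\int_0^t\|q(t'-t_0)\psi(t')\|\dd t'\qquad(t\ge0).
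\]
Hence, for $T\ge1$,
\begin{equation}\label{eq:diff}
\begin{gathered}
\limsup_{t_0\to\infty}\ \sup_{t\ge0}\|\psi_{s,t_0}(t)-\psi(t)\|\le Cm,\\
\limsup_{t_0\to\infty}\|\psi_{s,t_0}(t_0-T)-\psi(t_0-T)\|\le CT^{-1/2}m .
\end{gathered}
\end{equation}
By \eqref{eq:uniform} and $\|a^*(k)\xi\|\le\|a(k)\xi\|+\|k\|\|\xi\|$,
\[
\|\jp{x}^3\Phi(g_x^t)\xi\|\le C\|\jp{x}^{-3}\xi\|+C\int\jp{\nu-t}^{-3/2}\|a(\nu)\xi\|\dd\nu\dd\Sigma .
\]
Inserting \eqref{eq:pull} and \eqref{eq:diff}, we obtain
\begin{equation}\label{eq:fieldm}
\limsup_{t_0\to\infty}\ \sup_{t\ge t_0-T}\|\jp{x}^3\Phi(g_x^t)\psi_{s,t_0}(t)\|\le Cm .
\end{equation}
The case $s=0$, together with \eqref{eq:JK} and Duhamel's formula, yields
\begin{equation}\label{eq:cont}
\limsup_{t\to\infty}\ \sup_{\sigma\ge0}\|\jp{x}^{-3}e^{-i\sigma\Hp}\Pc\psi(t)\|\le C|\lambda|m .
\end{equation}

\emph{Step 2: ionization by a classical pulse.} For $\zeta\in\Pc\jp{x}^{-3}\HH$, let $\zeta_s$ be the solution of
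\begin{equation}\label{eq:out}
\zeta_s(t)=e^{-it\Hp}\zeta+is\int_t^\infty e^{-i(t-t')\Hp}q(t')\zeta_s(t')\dd t'.
\end{equation}
It solves the Schrödinger equation for $\Hp+sq(t)$. For $t\ge1$, the function $b(t)=\sup_{t'\ge t}\|\jp{x}^{-3}\zeta_s(t')\|$ satisfies $b(t)\le Ct^{-3/2}+Ct^{-1/2}b(t)$. Thus $b(t)=O(t^{-3/2})$. Let
\[
\zeta_-=\lim_{T\to\infty}e^{-iT\Hp}\Pd\zeta_s(-T).
\]
We claim that the vectors $\zeta_-$ span $\ran\Pd$ as $q$, $s$ and $\zeta$ vary.

Suppose that a unit vector $\varphi\in\ran\Pd$ is orthogonal to all of them. Let $\varphi_s$ be the solution for $\Hp+sq(t)$ that is asymptotic to $e^{-it\Hp}\varphi$ as $t\to-\infty$. Then $\langle\zeta_s(t),\varphi_s(t)\rangle=\langle\zeta_-,\varphi\rangle=0$. So $\lim_{t\to\infty}e^{it\Hp}\varphi_s(t)$ is orthogonal to all $\zeta$, and it lies in $\ran\Pd$. Hence the orbit $\{\varphi_s(t):t\in\R\}$ is precompact.

Apply Proposition \ref{prop:rigid} with $\lambda=0$, $t_n=n$ and $\Psi_n=e^{in\Hp}\varphi\otimes\Omega$. Hypothesis (a) is trivial. Hypothesis (b) holds because $\psi_s^n(t)\to\varphi_s(t)\otimes\Omega$ for every $t$. We obtain $q(t)e^{-it\Hp}\varphi=0$ for all $t$ and all pulses. So $e^{-it\Hp}\varphi$ vanishes on $\OO$ for all $t$, which contradicts Proposition \ref{prop:atom}(b). This proves the claim.

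\emph{Step 3: the bound states.} Fix $q,s,\zeta$, and put $d(t)=\jp{\zeta_s(t)|\psi_{s,t_0}(t_0+t)}$. Then
\[
i\partial_td=\lambda\jp{\zeta_s(t)|\Phi(g_x^{t_0+t})\psi_{s,t_0}(t_0+t)},
\]
which is integrable at $+\infty$. So the norm limit $d(\infty)$ exists.

For $s=0$ it equals $\jp{e^{it_0\Hp}\zeta|\psi_+}$, where $\psi_+$ is a weak limit point of $e^{it\Hp}\psi(t)$. This tends to zero as $t_0\to\infty$, because $e^{it_0\Hp}\zeta\to0$ weakly. By Lemma \ref{lem:late} and $\|\zeta_s(t)-e^{-it\Hp}\zeta\|\to0$, we get $d(\infty)\to0$ as $t_0\to\infty$ for every $s$.

Now integrate $\partial_td$ over $[-T,\infty)$, and use \eqref{eq:fieldm} and \eqref{eq:diff}:
\[
\limsup_{t\to\infty}\|\jp{\zeta_s(-T)|\psi(t)}\|\le(CT^{-1/2}+C_T|\lambda|)\,m .
\]
By \eqref{eq:out} and \eqref{eq:cont}, the part $\Pc\zeta_s(-T)$ contributes at most $C|\lambda|m$. So the same bound holds with $\Pd\zeta_s(-T)$ in place of $\zeta_s(-T)$.

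By Step 2 we can fix finitely many triples $(q,s,\zeta)$ whose vectors $\zeta_-$ form a basis of $\ran\Pd$. For large $T$, the corresponding vectors $\Pd\zeta_s(-T)$ also form a basis, with condition number bounded in $T$. Therefore
\[
\limsup_{t\to\infty}\|\Pd\psi(t)\|\le(CT^{-1/2}+C_T|\lambda|)\,m .
\]
Adding \eqref{eq:cont} with $\sigma=0$ gives $m\le(CT^{-1/2}+C_T|\lambda|)\,m$. Choose first $T$ and then $\lambda_0$ so that this factor is less than one for $|\lambda|<\lambda_0$. Then $m=0$.
\end{proof}

\end{document}
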